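\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem*{mresult}{Main Result}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\cP}{\mathcal P}
\newcommand{\ff}{\mathrm{GF}(2)}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\rk}{rk}

\title{Totally Unimodular Linear Programs with Polynomially\\ Bounded Data are in $\NC$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic parallel algorithm, of polynomial size and polylogarithmic depth, that finds an optimal vertex of any linear program with a totally unimodular constraint matrix and polynomially bounded integer data. Bounds on the number of near-minimum circuits in regular matroids were known to isolate such a vertex, but to our knowledge no polylogarithmic-depth algorithm could find it, even with randomness or quasi-polynomial size. The restriction on the data is necessary unless $\mathsf P=\NC$. As consequences, we obtain $\NC$ algorithms for listing the near-minimum circuits of an arbitrarily weighted regular matroid, for the minimum distance of regular codes, for closest vectors in totally unimodular lattices, and for recognizing totally unimodular matrices.
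\end{abstract}

\section{Introduction}

A matrix is \emph{totally unimodular} (TU) if each of its square submatrices has determinant $0$ or $\pm1$, and the column matroids of such matrices are the \emph{regular} matroids. We study whether linear programs with a TU constraint matrix can be solved in polylogarithmic parallel time. The best known special case is bipartite matching. It has long had randomized parallel algorithms \cite{KUW,MVV}, was placed in quasi-$\NC$ by Fenner, Gurjar, and Thierauf \cite{FGT}, and was recently placed in $\NC$ by Chatterjee, Ghosh, Gurjar, Raj, and Thierauf \cite{CGGRT}.

The recent work on counting circuits in regular matroids grew out of the effort to go beyond matchings. Gurjar, Thierauf, and Vishnoi \cite{GTV} bounded the number of near-minimum circuits, and deduced that explicit quasi-polynomial weights isolate a vertex of any $0/1$ polytope with TU faces. The count was extended and improved in \cite{GV,CCZ}, and Streit \cite{Str} proved that at most $(Km)^{2\alpha}$ circuits are \emph{$\alpha$-minimum}, that is, have weight at most $\alpha$ times the least weight of a circuit. Isolating a vertex, however, does not find it. For matchings a determinant reveals the isolated solution, and no such formula is available for a general TU matrix. We supply the missing algorithm.

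\begin{mresult}
There is an $\NC$ algorithm which, given a TU matrix $A$ and integer vectors $b,c,\ell,u$ written in unary, finds an optimal vertex of
\[
\min\{c^{\mathsf T}x\mid Ax=b,\ \ell\le x\le u\}
\]
or reports that the program is infeasible.
\end{mresult}

The algorithm also minimizes separable convex functions over the integer points (Theorem~\ref{thm:search}). We are not aware of an earlier randomized $\NC$ or quasi-$\NC$ algorithm, even for feasibility.

Unless $\mathsf P=\NC$, neither the bounds nor the costs can be allowed in binary. Indeed, computing the value of a maximum flow with binary capacities is $\mathsf P$-complete \cite{GSS}. That value is the optimum of a TU program in which only $u$ is large. As the value of a minimum cut, it is also the optimum of one in which only $c$ is large.

\paragraph{Implications.}
First, the counting bound becomes a deterministic parallel algorithm, with no restriction on the weights. This extends to all regular matroids the theorem of Karger and Motwani \cite{KM} that global minimum cuts can be found in $\NC$.

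\begin{theorem}\label{thm:list}
Fix $\alpha\ge1$. Given a regular matroid, by a TU or a binary representation, and positive rational weights written in binary, all $\alpha$-minimum circuits can be listed in $\NC$.
\end{theorem}

Next we turn to the codes and lattices studied in \cite{GV,Str}. A \emph{regular code} is a binary linear code whose parity-check matrix represents a regular matroid. A \emph{TU lattice} is a lattice $\ker(A)\cap\Z^m$ with $A$ totally unimodular.

\begin{theorem}\label{thm:apps}
Fix $\alpha\ge1$ and an integer $p\ge1$. The following can be computed in $\NC$:
\begin{enumerate}
\item the distance $d$ of a regular code, and all codewords of weight at most $\alpha d$;
\item all vectors of a TU lattice whose $\ell_p$-norm is at most $\alpha$ times the least nonzero norm;
\item a vector of a TU lattice that is $\ell_p$-closest to an integer target written in unary.
\end{enumerate}
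\end{theorem}

Finally, the hypothesis of the main result can itself be checked in parallel.

\begin{theorem}\label{thm:recognize}
Deciding whether a matrix is totally unimodular is in $\NC$.
\end{theorem}

\paragraph{Overview}
Section~\ref{sec:value} computes the optimal value. Seymour's theorem \cite{Sey} suggests cutting the matroid into graphic and cographic pieces, and this meets two obstacles.

The first is that the usual procedure finds one separation at a time. We split along balanced separations while they exist. When there is none, we remove the maximal small sides simultaneously (Lemma~\ref{lem:decompose}). These sides may overlap, so the remaining piece can still have $3$-separations. Lemma~\ref{lem:graphic} shows that they are harmless: the piece is a network for the primal program or for the dual one.

The second obstacle is the amount of information crossing a $3$-separation. A circuit crosses in boundedly many ways, so in a counting argument the far side can be replaced by three weights. A solution of a linear program sends an arbitrary vector of $\Z^2$ across, and the far side becomes a convex function of two variables that need not be separable. We show that this function satisfies the rhombus inequalities (Lemma~\ref{lem:rhombus}), and that every such function is the cost function of a small grid network (Lemma~\ref{lem:grid}). Each piece thereby becomes one minimum-cost flow problem.

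Circuit counting enters in Section~\ref{sec:search}, where it turns optimal values into an optimal vertex, and again in the applications of Section~\ref{sec:app}. We make no attempt to optimize exponents. Also, our algorithm reads the matrix, so it does not give an oblivious family of polynomially bounded isolating weights.

\paragraph{Related Work}
Seymour's decomposition underlies sequential algorithms for recognizing TU matrices \cite{Sch,Tru} and for bimodular integer programs \cite{AWZ}, as well as extended formulations for regular matroids \cite{AF}. Closest vectors in TU lattices can be found in sequential polynomial time \cite{MPSV}. On the parallel side, circuit counts give randomized algorithms for finding a basis with an independence oracle \cite{KPS,Str,CCZ}, and Chandrasekaran, Chekuri, and Zhu \cite{CCZ} use random deletion to find a smallest circuit.

Several of our ingredients have precedents. The description of separations by a closure problem is a parallel form of Truemper's method of induced separations \cite{Tru}. Functions satisfying the rhombus inequalities are, up to sign, the hives of Knutson and Tao \cite{KT}, or the two-variable $\mathrm M^\natural$-convex functions of Murota \cite{Mur}. Our grid is in the spirit of the flow representations of tropical Pl\"ucker functions in \cite{DKK}. Section~\ref{sec:search} combines the isolation argument of \cite{FGT,GTV} with the idea of testing candidate weights, due to Goldwasser and Grossman \cite{GG}. The flow problems are solved by the method of \cite{CGGRT}.

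\section{Preliminaries}

We use \cite{Oxl} for matroids and \cite{Sch} for TU matrices. An $\NC$ algorithm is a uniform family of circuits of polynomial size and polylogarithmic depth. We freely use $\NC$ algorithms for linear algebra over $\mathbb Q$ and $\ff$, determinants over $\mathbb Q[t]$, sorting, reachability, and shortest paths \cite{KR}.

For a finite family $F$ of vectors, $\spn F$ is its real span and $\Z F$ its integer span. A family $U$ is \emph{unimodular} if $\Z F=\spn F\cap\Z U$ for every subfamily $F$. Equivalently, its matrix of coordinates with respect to a basis chosen from $U$ is TU.

Throughout, $A$ is an $n\times m$ TU matrix with columns $(a_e)_{e\in E}$, column matroid $M$, and kernel $V$. We identify subsets of $E$ with families of columns, so that $\Z F=\spn F\cap\Z^n$ for $F\subseteq E$. We write $A_X$ for the submatrix with columns $X$. The projection $V|_X$ of $V$ to $\R^X$ is again the kernel of a TU matrix. So is $V^\perp$, and we let $A^*$ be such a matrix, obtained by transposing a standard form of $A$. Every integer vector $h\in V$ is a \emph{conformal} sum of signed circuits. Here a signed circuit is a $\{0,\pm1\}$-vector of $V$ whose support is a circuit, and conformal means that no cancellation occurs in the sum.

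A \emph{cost} is a function $f_e:\Z\to\Z\cup\{\infty\}$ that is finite exactly on a nonempty interval and convex there. It is \emph{$R$-bounded} if this interval and all finite values lie in $[-R,R]$. Put $f(x)=\sum_ef_e(x_e)$ and
\[
\opt(A,f)=\min\{f(x)\mid x\in V\cap\Z^E\}.
\]
Bounded costs are given by their values, with $R$ in unary. To \emph{freeze} a variable at $s$ is to give it cost $0$ at $s$ and $\infty$ elsewhere. Let $f_e^*(t)=\max_s(st-f_e(s))$ and $f^*(y)=\sum_ef_e^*(y_e)$.

\begin{lemma}\label{lem:dual}
Let $f$ be $R$-bounded and put $\Lambda=2mR+1$. Every integer $y\in V^\perp$ satisfies $-f^*(y)\le\opt(A,f)$. Some integer $y\in V^\perp$ with $\|y\|_\infty\le\Lambda$ attains equality if $\opt(A,f)$ is finite, and satisfies $-f^*(y)>mR$ otherwise.
\end{lemma}
\begin{proof}
The inequality follows from $f(x)+f^*(y)\ge x\cdot y=0$. Now add a second copy of each column, with cost $\Lambda|s|$. An integer solution that uses a new column costs more than $mR$. So the new optimum equals the old one if that is finite, and exceeds $mR$ otherwise. After linear interpolation of the costs, the new problem is a feasible TU linear program with integer data and finite optimum. It therefore has integer primal and dual optima. Its dual maximizes $-f^*(y)$ over $y\in V^\perp$ with $\|y\|_\infty\le\Lambda$.
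\end{proof}

For $X\subseteq E$, put $W_X=\spn X\cap\spn{E\setminus X}$ and $\lambda(X)=\dim W_X$. This is the connectivity function of $M$. It is symmetric, submodular, invariant under duality, and does not increase in minors. It also does not increase when an element in the closure or coclosure of $X$ is added to $X$. Symmetry and submodularity give
\begin{equation}\label{eq:posi}
\lambda(X\setminus Y)+\lambda(Y\setminus X)\le\lambda(X)+\lambda(Y).
\end{equation}
The matroid is \emph{$(k+1)$-connected} if $\lambda(X)\ge\min\{k,|X|,|E\setminus X|\}$ for all $X$.

\begin{theorem}[Seymour \cite{Sey}; see {\cite[Chapter 13]{Oxl}}]\label{thm:seymour}
Let $N$ be a $3$-connected regular matroid that is not graphic, cographic, or isomorphic to $R_{10}$. Then $N$ has a minor isomorphic to $R_{12}$ and a set $Z$ with $\lambda(Z)=2$ that contains exactly six elements of this minor.
\end{theorem}

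The matroid $R_{10}$ has no triangles. The matroid $R_{12}$ is simple, binary, and isomorphic to its dual, and its two triangles are disjoint. Consequently,
\begin{equation}\label{eq:r12}
\text{no set $Z$ of five or seven elements of $R_{12}$ has $\lambda(Z)\le2$.}
\end{equation}
Indeed, such a five-element set would have rank at most three in $R_{12}$ or its dual, and any five points of the Fano plane contain two intersecting triangles.

\begin{theorem}[Streit \cite{Str}]\label{thm:count}
There is an absolute constant $K$ such that, for all $\alpha\ge1$, a regular matroid with at most $m$ elements and positive weights has at most $(Km)^{2\alpha}$ $\alpha$-minimum circuits.
\end{theorem}

A digraph \emph{realizes} a family of vectors if its arcs correspond to the vectors and its circulations are exactly the linear dependencies among them. The next two propositions follow from known methods and are proved in the appendices.

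\begin{proposition}\label{prop:flow}
If $A$ is the incidence matrix of a digraph and $f$ is bounded, then $\opt(A,f)$ can be computed in $\NC$.
\end{proposition}

\begin{proposition}\label{prop:realize}
Given a unimodular family of nonzero vectors whose matroid is graphic and has a $3$-connected simplification, a digraph realizing it can be found in $\NC$.
\end{proposition}

\section{Computing the Optimal Value}\label{sec:value}

Until the proof of Theorem~\ref{thm:value}, fix $k\in\{1,2\}$ and assume that $M$ is $(k+1)$-connected with $m\ge4$. A \emph{port} is a set $X$ with $\lambda(X)=k$ and $|X|,|E\setminus X|>k$. All partitions of $E$ considered below have only singletons and ports as parts.

\subsection{Decomposing the Matroid in Parallel}

We first describe how a port is attached to the rest of the matroid.

\begin{lemma}\label{lem:port}
For each port $X$ we can compute in $\NC$ a basis $v_1,\dots,v_k$ of the lattice $W_X\cap\Z^n$ with the following property. Put $T_X=\{v_1\}$ if $k=1$, and $T_X=\{v_1,v_2,v_1-v_2\}$ if $k=2$. Then the subspaces $\spn F\cap W_X$ with $F\subseteq X$ are exactly the spans of subsets of $T_X$. We may take $T_{E\setminus X}=T_X$.
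\end{lemma}
\begin{proof}
Write $W=W_X$ and $Y=E\setminus X$. Call a one-dimensional space $\spn F\cap W$ with $F\subseteq X$ an \emph{$X$-line}, and define $Y$-lines likewise. Given $F$, this line is spanned by $A_Fh_F$ for some fundamental signed circuit $h$ of $F\cup Y$. That vector has entries of absolute value at most $m$, so a primitive vector on the line can be found in $\NC$. This settles $k=1$. Let $k=2$.

We claim that for any basis $w_1,w_2$ of $W$ we can find an $X$-line containing neither vector. Extend $w_1,w_2$ by elements of $X$ to a basis $B$ of $\spn X$. Form the bipartite graph joining each element of $X\setminus B$ to the members of $B$ that occur in its expansion. Suppose $w_1$ and $w_2$ lie in different components. Then $X$ has a partition $X_1\cup X_2$ with $\spn X=\spn{X_1,w_1}\oplus\spn{X_2,w_2}$. This gives $W_{X_i}\subseteq\spn{w_i}$, so $|X_i|\le1$ by $3$-connectivity, contrary to $|X|\ge3$. Hence there is a shortest path $w_1,e_1,b_1,\dots,b_{s-1},e_s,w_2$. Let $F$ consist of $e_1,\dots,e_s$ and the members of $B$ off the path. Since the path is induced, there is up to scaling one nonzero combination of the $e_i$ in which all the $b_i$ cancel, and it involves both $w_1$ and $w_2$. So $\spn F\cap W$ is the required line. Three applications of the claim give three distinct $X$-lines. Likewise there are at least three $Y$-lines.

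Call two lines \emph{adjacent} if their primitive vectors form a basis of $W\cap\Z^n$. An $X$-line $\spn F\cap W$ and a different $Y$-line $\spn{F'}\cap W$ are adjacent. Indeed, each $z\in W\cap\Z^n$ lies in $\spn{F\cup F'}$, so $z=p+p'$ with $p\in\Z F$ and $p'\in\Z F'$, and both summands lie in $W$.

Two distinct lines have at most two common neighbors, since the equations $\det(z,w)=\pm1$ and $\det(z,w')=\pm1$ have four solutions $z$. Let $S$ be a triple of $X$-lines and $S'$ a triple of $Y$-lines. If $|S\cap S'|\le1$, then two lines of $S\setminus S'$ have three common neighbors, which is impossible. If $|S\cap S'|=2$, then the common lines are spanned by a lattice basis $w,w'$ and the other two by $w+w'$ and $w-w'$. The last two are not adjacent, which is again impossible. So $S=S'$. Thus the $X$-lines and the $Y$-lines are the same three pairwise adjacent lines, and their primitive vectors have the stated form after a choice of signs.
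\end{proof}

For a singleton $P=\{e\}$ put $T_P=\{a_e\}$. The \emph{torso} $A[\cP]$ of a partition $\cP$ is the disjoint union of the families $T_P$ over $P\in\cP$. We will use the following observation repeatedly:
\begin{equation}\label{eq:sum}
\text{if $z_P\in\spn P$ for all $P\in\cP$ and $\textstyle\sum_Pz_P=0$, then $z_P\in W_P=\spn{T_P}$ for all $P$.}
\end{equation}

\begin{lemma}\label{lem:torso}
The torso is unimodular, and a union of parts has the same connectivity in the torso as in $M$. In particular, $X\cup T_X$ is unimodular for every port $X$.
\end{lemma}
\begin{proof}
The statement on connectivity follows from \eqref{eq:sum}. Take subfamilies $T'_P\subseteq T_P$ and an integer vector $z$ in the span of their union. Choose $F_P\subseteq P$ with $\spn{F_P}\cap W_P=\spn{T'_P}$. Then $z=\sum_Pz_P$ with $z_P\in\Z F_P$. Since $z\in\sum_PW_P$, observation \eqref{eq:sum} gives $z_P\in W_P$. Hence $z_P\in\spn{T'_P}\cap\Z^n=\Z T'_P$, as required. For the last statement, use the partition whose only port is $E\setminus X$.
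\end{proof}

Call a union $Z$ of parts of $\cP$ \emph{separating} if $\lambda(Z)\le k$. For $k=1$, a set is \emph{thin} if it is a part. For $k=2$, it is thin if it can be built from one part by adding singleton parts one at a time, with all intermediate sets and the final set separating. The partition is \emph{reduced} if, for every separating $Z$, either $Z$ or $E\setminus Z$ is contained in a thin set. It is \emph{small} if it has at most $16$ parts.

Suppose a port $X$ is a union of at least two parts of $\cP$, with at least two parts outside it. To \emph{split} $\cP$ along $X$ is to replace it by two adjacent nodes: the partition in which $X$ is merged into one part, and the partition in which $E\setminus X$ is. A \emph{decomposition} is a tree obtained by repeated splitting from the partition into singletons, where an existing edge stays with the node that retains its port. Each element is a singleton part of exactly one node, and the ports of a node are the sets of elements in the branches at that node. Every node has at least three parts, so there are at most $m$ nodes.

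\begin{lemma}\label{lem:decompose}
A decomposition in which every node is small or reduced can be computed in $\NC$.
\end{lemma}
\begin{proof}
Consider a node $\cP$ with $p>16$ parts. The \emph{weight} of a union of parts is the number of parts in it. A separating set is \emph{light} if its weight is less than $p/4$, and \emph{balanced} if its weight is in $[p/4,3p/4]$.

\begin{claim}
We can compute in $\NC$ a list of separating sets such that either some listed set is balanced, or every separating set of weight at most $p/2$ is contained in a light listed set.
\end{claim}
\begin{proof}[Proof of Claim]
Take a standard form $[I\ D]$ of $A$, with the rows of $D$ indexed by a basis $B$ and its columns by $B'=E\setminus B$. Then
\[
\lambda(Z)=\rk D[B\cap Z,B'\setminus Z]+\rk D[B\setminus Z,B'\cap Z].
\]
In parallel, try all pairs of nonsingular, possibly empty, submatrices $D[R_1,C_1]$ and $D[R_2,C_2]$ with $|R_1|+|R_2|\le k$. Let $\mathcal F$ consist of the unions of parts $Z$ for which these are maximal nonsingular submatrices of the two displayed blocks. The families $\mathcal F$ together consist of all separating sets. A union of parts $Z$ belongs to $\mathcal F$ exactly when it contains $R_1\cup C_2$, avoids $R_2\cup C_1$, and satisfies
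\[
\begin{aligned}
i\in Z\Rightarrow j\in Z&\quad\text{whenever bordering $D[R_1,C_1]$ by row $i$ and column $j$ raises its rank},\\
j\in Z\Rightarrow i\in Z&\quad\text{whenever bordering $D[R_2,C_2]$ by row $i$ and column $j$ raises its rank}.
\end{aligned}
\]
Being a union of parts is also a set of implications. Compute the transitive closure of all the implications and sort its strong components topologically. If $\mathcal F\ne\varnothing$, this gives a chain $Z_0\subset\dots\subset Z_s$ in $\mathcal F$ from its least to its greatest member, such that each member of $\mathcal F$ contains or avoids each $Z_{i+1}\setminus Z_i$. List the chain and, for each $e\notin Z_0$, the greatest member avoiding $e$.

Suppose no listed set is balanced, and let $Z\in\mathcal F$ have weight at most $p/2$. Then $Z_0$ is light. If $Z_s$ is light we are done. Otherwise some $Z_{i+1}\setminus Z_i$ has weight greater than $p/2$, so $Z$ avoids it. The greatest member avoiding it is listed, contains $Z$, and has weight less than $p/2$. It is therefore light.
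\end{proof}

If a balanced set is found, split along it. Both new nodes have at most $3p/4+1$ parts.

Otherwise every separating set of weight at most $p/2$ is light, and the list includes all maximal light sets. Let $\mathcal X$ consist of those with more than $k$ elements. Distinct $X,X'\in\mathcal X$ share fewer than $k$ elements. If they shared more, then $\lambda(X\cap X')\ge k$, so $X\cup X'$ would be separating by submodularity, and hence light. Let $X^\circ$ be the set of elements of $X$ in no other member of $\mathcal X$.

For $k=1$ we have $X^\circ=X$. For $k=2$, shared elements are singleton parts, and they can be removed from $X$ one at a time without losing separation. To see this, let $Y\subseteq X$ be separating and $Y\cap X'=\{e\}$. Then $\lambda(X'\setminus\{e\})\ge2$, so \eqref{eq:posi} gives $\lambda(Y\setminus\{e\})\le2$.

Thus the sets $X^\circ$ are disjoint and separating. Split simultaneously along all of them that have more than $k$ elements and are not already parts. Each outer node has at most $p/4+1$ parts. In the central node every $X\in\mathcal X$ is thin, and so is every nonempty light set with at most $k$ elements. Every separating set of the central node is light or has a light complement in $\cP$. So the central node is reduced, and we do not process it further.

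Processing all remaining nodes in parallel, we finish in $O(\log m)$ rounds.
\end{proof}

\subsection{Reduction to Minimum-Cost Flows}

We need the standard fact that unimodularity survives gluing along a point or a triangle.

\begin{lemma}\label{lem:glue}
Let $T$ be empty, a nonzero vector, or a triple $\{v_1,v_2,v_1-v_2\}$ of rank two. If unimodular families $U_1,U_2$ both contain $T$ and $\spn{U_1}\cap\spn{U_2}=\spn T$, then $U_1\cup U_2$ is unimodular.
\end{lemma}
\begin{proof}
Let $F_i\subseteq U_i$. Then $\spn{F_i}\cap\spn T=\spn{T_i}$ for some $T_i\subseteq T$. Otherwise the three vectors of $T$ would be nonzero and parallel modulo $\spn{F_i}$, hence equal up to sign by unimodularity, which is impossible. Let $z=z_1+z_2\in\spn{F_1\cup F_2}$ with $z_i\in\Z U_i$. Then $z_i\in\spn{F_i\cup T}$, so $z_i\in\Z(F_i\cup T)$. After subtracting an element of $\Z(F_1\cup F_2)$, we may assume $z\in\Z T$. Now $z\in\spn{T_1\cup T_2}$, and so $z\in\Z(T_1\cup T_2)\subseteq\Z(F_1\cup F_2)$.
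\end{proof}

Ports and reduced partitions are the same for $A$ and $A^*$. We mark objects defined from $A^*$ with a star. For a part $P$ we have $W_P=A_P(V|_P)$ and $W^*_P=A^*_P(V^\perp|_P)$. Since $\ker A_P=(V^\perp|_P)^\perp$ and $\ker A^*_P=(V|_P)^\perp$, the formula
\[
[A_Px,\,A^*_Py]=x\cdot y\qquad(x\in V|_P,\ y\in V^\perp|_P)
\]
defines a nondegenerate pairing between $W_P$ and $W_P^*$.

\begin{lemma}\label{lem:graphic}
Let $k=2$, and let $\cP$ be reduced and not small. A digraph realizing $A[\cP]$ or $A^*[\cP]$ exists and can be found in $\NC$.
\end{lemma}
\begin{proof}
For each port $P\in\cP$, take a new coordinate vector $u$ and add $Y_P=\{u,u+v_1,u+v_2\}$ to the torso. Call the resulting family, and its matroid, $N$. The set $K_P=T_P\cup Y_P$ is a copy of $M(K_4)$, and $Y_P$ is a cocircuit of $N$. By Lemma~\ref{lem:glue}, $N$ is unimodular. We identify each port $P$ with $K_P$. A union of parts then has the same connectivity in $N$ as in $M$.

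Any $Z\subseteq E(N)$ can be \emph{straightened} into a union of parts by moving one element at a time between $Z$ and its complement, without ever increasing $\lambda(Z)$. Indeed, for each port $P$ one side contains two elements of $Y_P$. Move the third element to that side, as it is in the coclosure. Then move the elements of $T_P$ there, as they are in the closure.

\begin{claim}\label{cl:conn}
The simplification of $N$ is $3$-connected.
\end{claim}
\begin{proof}[Proof of Claim]
A cocircuit that meets some $K_P$ contains at least three of its elements. A cocircuit $C$ that avoids every $K_P$ consists of singleton parts and has $\lambda(C)<|C|$. Since $M$ is $3$-connected, $C$ has at least three elements, and no two are parallel. So every cocircuit meets at least three parallel classes. Therefore a set meeting at most two parallel classes has a spanning complement, and its connectivity equals its rank.

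Now straighten a set with connectivity at most one. At the end, one side has at most one element. Undo the moves in order. If that side has rank at most one before a step, then after the step it meets at most two parallel classes, so it still has rank at most one. Hence one of the original sides lies in a parallel class, and it is empty if the connectivity was zero.
\end{proof}

\begin{claim}\label{cl:either}
The matroid $N$ is graphic or cographic.
\end{claim}
\begin{proof}[Proof of Claim]
If $\cP$ has a port then $N$ has a triangle, and otherwise $N=M$ is simple with more than $16$ elements. So the simplification of $N$ is not $R_{10}$. Suppose the claim fails. Then Theorem~\ref{thm:seymour} gives an $R_{12}$-minor of $N$ and a set $Z$ with $\lambda(Z)=2$ containing six of its elements. Straighten $Z$. By \eqref{eq:r12}, each side keeps exactly six elements of the minor.

As $\cP$ is reduced, one side now lies in a thin set. In $N$, the elements of a thin set can be ordered so that every initial segment has connectivity at most two. If the set is built from a port $P$, start with $Y_P$ and then $T_P$. Some initial segment contains exactly five elements of the minor, contrary to \eqref{eq:r12}.
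\end{proof}

\begin{claim}
The matroid of $A^*[\cP]$ is isomorphic to the dual of $N\setminus\bigcup T_P$, where the union is over the ports of $\cP$.
\end{claim}
\begin{proof}[Proof of Claim]
For $F\subseteq P$, the orthogonal complement of $V|_P\cap\R^F$ in $\R^P$ is $\ker A^*_P+\R^{P\setminus F}$. So the annihilator of $\spn F\cap W_P$ is the intersection of $W_P^*$ with the span of the columns of $A^*_{P\setminus F}$. By Lemma~\ref{lem:port}, the three vectors of $T_P^*$ annihilate the three vectors of $T_P$, one each.

Let $\overline V=\{(z_P)\in\bigoplus_PW_P\mid\sum_Pz_P=0\}$. It is the image of $V$, and it is the annihilator of the corresponding image of $V^\perp$. Hence the row space of $A^*[\cP]$ consists of the vectors $([z_P,t])_{P\in\cP,\,t\in T_P^*}$ with $z\in\overline V$.

The linear dependencies of $N\setminus\bigcup T_P$ are also parametrized by $\overline V$. If $z_P=\eta_1v_1+\eta_2v_2$, the coefficients on $Y_P$ are $-\eta_1-\eta_2$, $\eta_1$, and $\eta_2$. These three functionals also annihilate the three vectors of $T_P$, one each. So the two spaces agree up to permuting and scaling coordinates.
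\end{proof}

If $N$ is graphic, apply Proposition~\ref{prop:realize} to it and delete the arcs of the sets $Y_P$. If $N$ is cographic, the last claim shows that $A^*[\cP]$ is graphic. The family built from $A^*$ as $N$ was built from $A$ is then graphic too, since it adds a vertex of degree three to each triangle $T_P^*$. Claim~\ref{cl:conn} and Proposition~\ref{prop:realize} apply to that family. We run both computations and keep an output that passes verification by linear algebra.
\end{proof}

Given costs $f$, the \emph{table} of a port $X$ is the function
\[
\Phi_X(z)=\min\Big\{\sum_{e\in X}f_e(x_e)\Bigm|x\in\Z^X,\ A_Xx=z\Big\},\qquad z\in W_X\cap\Z^n.
\]
We write $z$ in the coordinates $v_1,\dots,v_k$. Since $X\cup T_X$ is unimodular, $z=A_Xx$ implies $\|z\|_\infty\le\|x\|_1$. Conversely, expanding $z$ in a basis from $X$ gives an integer $x$ with $A_Xx=z$ and $\|x\|_\infty\le\|z\|_1$. In particular, for $R$-bounded costs a table is infinite outside $[-mR,mR]^k$, and its finite values lie in $[-mR,mR]$. For a singleton put $\Phi_{\{e\}}(sa_e)=f_e(s)$. By \eqref{eq:sum},
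\begin{equation}\label{eq:local}
\opt(A,f)=\min\Big\{\sum_{P\in\cP}\Phi_P(z_P)\Bigm|\sum_{P\in\cP}z_P=0\Big\}.
\end{equation}

A function $\Phi$ on $\Z^2$ satisfies the \emph{rhombus inequalities} if
\[
\Phi(z+d_1)+\Phi(z+d_2)\le\Phi(z)+\Phi(z+d_1+d_2)
\]
for all $z$, whenever $(d_1,d_2)$ is $(v_1,v_2)$, $(v_1,v_1-v_2)$, or $(v_2,v_2-v_1)$.

\begin{lemma}\label{lem:rhombus}
Let $X$ be any family such that $X\cup\{v_1,v_2,v_1-v_2\}$ is unimodular, where $v_1,v_2$ are independent. Give $X$ costs, not necessarily bounded, and define $\Phi_X$ on $\Z\{v_1,v_2\}$ as above. If $\Phi_X$ never equals $-\infty$, it satisfies the rhombus inequalities.
\end{lemma}
\begin{proof}
We may assume the right side is finite. Let $x$ and $x'$ attain $\Phi_X(z)$ and $\Phi_X(z+d_1+d_2)$. The vector $(x'-x,-1,-1)$ is a dependency of the unimodular family $(X,d_1,d_2)$. Write it as a conformal sum of signed circuits.

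Suppose one of these circuits is $C\cup\{d_1,d_2\}$ with $C\subseteq X$. Then $d_1+d_2\in\spn C$ and $d_1\notin\spn C$, so $d_1-d_2\equiv2d_1$ modulo $\spn C$. Thus $d_1$ lies in the real span of $C\cup\{d_1-d_2\}$ but not in its integer span. In all three cases $d_1-d_2$ is, up to sign, one of $v_1,v_2,v_1-v_2$. This contradicts unimodularity.

So the circuit containing $d_1$ gives a vector $h\in\{0,\pm1\}^X$ with $A_Xh=d_1$ and with each $h_e$ between $0$ and $x'_e-x_e$. The vectors $x+h$ and $x'-h$ are feasible for $z+d_1$ and $z+d_2$. By convexity in each coordinate, their total cost is at most that of $x$ and $x'$.
\end{proof}

\begin{lemma}\label{lem:grid}
Let $\Phi:\{0,\dots,L\}^2\to\Z$ satisfy the rhombus inequalities. We can construct in $\NC$ a network with $O(L^2)$ unit-capacity arcs and terminals $\mathsf a,\mathsf b,\mathsf t$ such that, for all $0\le i,j\le L$, the least cost of sending $i$ units from $\mathsf a$ and $j$ units from $\mathsf b$ to $\mathsf t$ is $\Phi(i,j)-\Phi(0,0)$. No other amounts can be sent, and the arc costs have absolute value at most $4\max|\Phi|$.
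\end{lemma}
\begin{proof}
Put $a(r,s)=\Phi(r,s)-\Phi(r-1,s)$ and $b(r,s)=\Phi(r,s)-\Phi(r,s-1)$, and let
\[
\gamma(r,s)=a(r,s)-a(r,s-1)=b(r,s)-b(r-1,s).
\]
The rhombus inequalities read
\begin{equation}\label{eq:hive}
\gamma(r,s)\ge0,\qquad a(r,s)\le a(r+1,s-1),\qquad b(r,s)\le b(r-1,s+1).
\end{equation}
They imply that $a$ and $b$ are nondecreasing in both arguments.

Take cells $(r,s)\in\{1,\dots,L\}^2$. Each cell has an entry vertex and an exit vertex, joined by two parallel arcs of costs $0$ and $\gamma(r,s)$. Row $r$ is a path from $\mathsf a$ through the cells $(r,1),\dots,(r,L)$ to $\mathsf t$, and its first arc costs $a(r,0)$. Column $s$ is a path from $\mathsf b$ through $(1,s),\dots,(L,s)$ to $\mathsf t$, and its first arc costs $b(0,s)$. All other arcs are free.

Send one unit along each of the first $i$ rows and the first $j$ columns, using the arc of cost $\gamma(r,s)$ only where two units meet. The cost is
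\[
\sum_{r\le i}a(r,0)+\sum_{s\le j}b(0,s)+\sum_{r\le i,\,s\le j}\gamma(r,s)=\Phi(i,j)-\Phi(0,0).
\]
We show that this flow is optimal. If $i=0$ or $j=0$, this follows from monotonicity and $\gamma\ge0$. Let $i,j\ge1$. Subtracting a linear function from $\Phi$ changes the cost of all competing flows equally, so we may assume $a(i,j)=b(i,j)=0$.

It suffices to find a potential $\pi$ such that $\pi(\text{head})-\pi(\text{tail})$ is at least the cost on each used arc, and at most the cost on each unused arc. Give the terminals potential zero. Give the entry and exit of cell $(r,s)$ the potentials $\psi(a(r,s-1),b(r-1,s))$ and $\psi(a(r,s),b(r,s))$, where
\[
\psi(\alpha,\beta)=\begin{cases}
\max\{\alpha,\beta\}&\text{if }r\le i,\ s\le j,\\
\min\{0,\alpha\}&\text{if }r>i,\ s\le j,\\
\min\{0,\beta\}&\text{if }r\le i,\ s>j,\\
0&\text{if }r>i,\ s>j.
\end{cases}
\]
By monotonicity, all potentials are nonpositive. Across a cell the potential rises by $\gamma(r,s)$ in the first case, by an amount in $[0,\gamma(r,s)]$ in the next two, and by zero in the last. This matches the use of two, one, and zero arcs. By symmetry, it remains to check the other arcs of the rows.

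Consider an unused row $r>i$. Its first arc is correct, because $\min\{0,a(r,0)\}\le a(r,0)$. On its other arcs the potential does not change. For the arc leaving cell $(r,j)$, this uses $a(r,j)\ge a(i,j)=0$.

Consider a used row $r\le i$. Its first arc is correct by the definition of $\psi$, and its last arc is correct because potentials are nonpositive. On the arc from $(r,s)$ to $(r,s+1)$ with $s\ne j$, the potential does not decrease, by the last inequality in \eqref{eq:hive}. For $s=j<L$ we need in addition that $a(r,j)\le b(r-1,j+1)$. Put
\[
\delta(r)=b(r-1,j+1)-a(r,j)=\Phi(r-1,j+1)-\Phi(r,j).
\]
By \eqref{eq:hive}, $\delta(r+1)-\delta(r)=a(r,j+1)-a(r+1,j)\le0$ and $\delta(i)\ge b(i,j)-a(i,j)=0$. So $\delta(r)\ge0$ for all $r\le i$.
\end{proof}

\begin{lemma}\label{lem:node}
Let $k=2$, and let $\cP$ be reduced and not small. Given $R$-bounded costs $f$ and the tables of the ports of $\cP$, we can compute $\opt(A,f)$ in $\NC$.
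\end{lemma}
\begin{proof}
If some table is identically infinite, so is the optimum. Assume otherwise. Put $\Lambda=2mR+1$ and $L=m\Lambda$, and apply Lemma~\ref{lem:graphic}.

Suppose we obtain a digraph realizing $A[\cP]$. Replace the table of each port by
\[
\widetilde\Phi_P(z)=\min_{z'}\big(\Phi_P(z')+\Lambda\|z-z'\|_1\big).
\]
This function is finite. It is the table of $P\cup\{v_1,v_2\}$ with cost $\Lambda|s|$ on the two new vectors, so it satisfies the rhombus inequalities. Consider the minimum in \eqref{eq:local} with these tables, restricted to $[-L,L]^2$. A solution that pays a penalty costs more than $mR$. So this minimum equals $\opt(A,f)$ if the latter is finite, and exceeds $mR$ otherwise.

Since $v_1$, $v_2$, and $v_1-v_2$ are all arcs, the arcs $v_1$ and $v_2$ have a common head or a common tail. In the first case, attach the network of Lemma~\ref{lem:grid} for the function $\widetilde\Phi_P(i-L,j-L)$ on $\{0,\dots,2L\}^2$, with $\mathsf t$ at the common head and $\mathsf a,\mathsf b$ at the two tails. In the second case, attach the reversed network. Freeze the arcs $v_1,v_2$ at $-L$ and the third arc at $0$. After doing this for every port, we have a circulation problem with polynomially bounded costs whose optimum differs from the desired minimum by a known constant. Apply Proposition~\ref{prop:flow}.

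Suppose instead that the digraph realizes $A^*[\cP]$. Let $\Psi_P$ be the table of a port for the matrix $A^*$ and the costs $f^*$. We claim that
\begin{equation}\label{eq:conj}
\Psi_P(z^*)=\max_z\big([z,z^*]-\Phi_P(z)\big).
\end{equation}
Choose an integer $y^0$ with $A_P^*y^0=z^*$ and $\|y^0\|_\infty\le\|z^*\|_1$. The left side minimizes $\sum_{e\in P}f_e^*(y_e)$ over the integer points of $y^0+(V|_P)^\perp$. The right side maximizes $x\cdot y^0-\sum_{e\in P}f_e(x_e)$ over the integer points of $V|_P$. They agree by Lemma~\ref{lem:dual}, applied to $V|_P$ with the costs $f_e(s)-y_e^0s$.

By \eqref{eq:conj}, $\Psi_P$ is finite, and on $[-L,L]^2$ it is polynomially bounded and computable in $\NC$. It satisfies the rhombus inequalities by Lemma~\ref{lem:rhombus}. So the same network construction minimizes $f^*(y)$ over the integer $y\in V^\perp$ with $|y_e|\le\Lambda$ on singleton parts and $A^*_Py_P\in[-L,L]^2$ on ports. These vectors include all those with $\|y\|_\infty\le\Lambda$. By Lemma~\ref{lem:dual}, the minimum determines $\opt(A,f)$.
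\end{proof}

\subsection{Combining the Local Solutions}

A \emph{solver} for a partition is an $\NC$ algorithm that computes $\opt(A,f)$, for any bounded $f$, from $f$ and the tables of its ports. A small partition has a solver that tries all possibilities in \eqref{eq:local}. A decomposition may have linear depth, so we cannot simply work up from its leaves.

\begin{lemma}\label{lem:combine}
Given a decomposition with a solver for each node, $\opt(A,f)$ can be computed in $\NC$.
\end{lemma}
\begin{proof}
Root the tree, and let $X_\tau$ be the set of elements that are singleton parts in the subtree of a node $\tau$. For the root, $X_\tau=E$ and we regard $\opt(A,f)=\Phi_E(0)$ as a table with one entry. At each node, mark as \emph{heavy} a child with the largest subtree. A path from the root meets at most $\log_2m$ other children. Hence we can process the paths formed by heavy edges in $O(\log m)$ rounds, treating a path once the tables of all subtrees hanging from it are known.

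Let $\tau$ be a node on such a path, with heavy child $\sigma$. If $\tau$ is a leaf, put $X_\sigma=\varnothing$ and $\Phi_\varnothing(0)=0$. For $z\in W_{X_\tau}$ and $z'\in W_{X_\sigma}$ with integer coordinates in $[-mR,mR]$, let $G_\tau(z,z')$ be the least cost of an integer vector on $X_\tau\setminus X_\sigma$ whose image under $A$ is $z-z'$. Then
\begin{equation}\label{eq:dp}
\Phi_{X_\tau}(z)=\min_{z'}\big(G_\tau(z,z')+\Phi_{X_\sigma}(z')\big).
\end{equation}
To compute $G_\tau(z,z')$, freeze the variables of $E\setminus X_\tau$ at an integer vector with image $-z$, and those of $X_\sigma$ at one with image $z'$. These vectors can be chosen so that the new costs are $2mR$-bounded. The tables of the frozen ports have a single finite entry, and the other tables at $\tau$ are known. So the solver applies.

All entries of all matrices $G_\tau$ on the path can be computed simultaneously. By \eqref{eq:dp}, their min-plus product is the table at the top of the path, and a balanced product tree evaluates it in $\NC$. Every table computed is an exact table of the original instance, so the bounds do not grow from round to round.
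\end{proof}

\begin{theorem}\label{thm:value}
For any TU matrix $A$ and bounded costs $f$, the value $\opt(A,f)$ can be computed in $\NC$.
\end{theorem}
\begin{proof}
The optimum is additive over the components of $M$, which can be read from a standard form of $A$. Components with fewer than four elements are handled by enumeration. So assume that $M$ is connected and $m\ge4$. If $M$ is $3$-connected, apply Lemmas~\ref{lem:decompose}, \ref{lem:node}, and~\ref{lem:combine} with $k=2$.

In general, apply Lemma~\ref{lem:decompose} with $k=1$. By Lemma~\ref{lem:torso}, the torso of a reduced node is unimodular and $3$-connected, with one element for each part. A table that is not identically infinite is an $mR$-bounded cost. Indeed, by integrality it is the value of a linear program as a function of its right-hand side, and is therefore convex. So \eqref{eq:local} is an instance of the $3$-connected case. This gives a solver for each node, and Lemma~\ref{lem:combine} finishes the proof.
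\end{proof}

\section{Finding an Optimal Vertex}\label{sec:search}

Interpolate the costs linearly, and let $Q_f$ be the set of real minimizers of $f$ on $V$.

\begin{theorem}\label{thm:search}
For any TU matrix $A$ and bounded costs $f$ with finite optimum, a vertex of $Q_f$ can be found in $\NC$. This vertex is an integer vector.
\end{theorem}
\begin{proof}
Let $y$ attain equality in Lemma~\ref{lem:dual}. A vector $x\in V$ is optimal exactly when $f_e(x_e)+f_e^*(y_e)=x_ey_e$ for all $e$. Each of these conditions confines $x_e$ to an interval with integer ends. So $Q_f$ is the intersection of $V$ with an integer box, and is an integral polytope. We find the smallest such box $\prod_e[\ell_e,u_e]$ by restricting $f_e$ to each single value in turn and applying Theorem~\ref{thm:value}, all in parallel.

We maintain a face $Q$ of $Q_f$, described in this way by its smallest box. Let $S=\{e\mid\ell_e<u_e\}$. A relative interior point of $Q$ can move in both directions along any signed circuit supported in $S$. If $S$ contains no circuit, $Q$ is a single point and we stop. Otherwise let $g(S)$ be the size of a smallest circuit in $S$. It is the minimum, over $e\in S$, of the least value of $\|x\|_1$ among $x\in V\cap\{0,\pm1\}^E$ with support in $S$ and $x_e=1$. So Theorem~\ref{thm:value} computes it.

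By Theorem~\ref{thm:count}, $S$ contains at most $(Km)^4$ circuits of size at most $2g(S)$. Number the elements $1,\dots,m$, and take a polynomially bounded prime $q>m(Km)^4$. For $0\le j<q$, put $w^{(j)}_e=j^e\bmod q$. A signed circuit $h$ satisfies $w^{(j)}\cdot h=0$ for at most $m$ values of $j$, since $\sum_eh_et^e$ is a nonzero polynomial modulo $q$. So some $w^{(j)}$ is orthogonal to none of these short signed circuits.

For all $j$ in parallel, compute the face of $Q$ minimizing $w^{(j)}$ and its set $S_j$ of nonconstant coordinates. Every signed circuit in $S_j$ is orthogonal to $w^{(j)}$. Hence for some $j$, either $S_j$ contains no circuit or $g(S_j)>2g(S)$. Pass to the first such face. The process stops within $\lfloor\log_2m\rfloor+1$ rounds.
\end{proof}

\begin{proof}[Proof of Main Result]
If $\ell\not\le u$, the program is infeasible. Otherwise use the TU matrix $[A\ {-I}]$. Freeze the new variables at $b$, and give $x_e$ the cost $c_es$ on $[\ell_e,u_e]$. Theorem~\ref{thm:value} decides feasibility. Theorem~\ref{thm:search} finds a vertex of the optimal face, which is an optimal vertex of the program.
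\end{proof}

\section{Applications to Circuits, Codes, and Lattices}\label{sec:app}

The next lemma converts any polynomial counting bound into a parallel listing algorithm.

\begin{lemma}\label{lem:enumerate}
Let $A$ be TU and $f$ bounded. Given a threshold $\theta$ and, in unary, an upper bound on the size of $\mathcal S=\{x\in V\cap\Z^E\mid f(x)\le\theta\}$, we can list $\mathcal S$ in $\NC$.
\end{lemma}
\begin{proof}
Theorem~\ref{thm:value} decides whether a partial assignment extends to a member of $\mathcal S$. Arrange the coordinates at the leaves of a balanced binary tree. At each node, we list the projection of $\mathcal S$ to the coordinates below it. At a leaf, test every value. At an inner node, test every pair of entries from the lists of its children. No list is longer than $|\mathcal S|$.
\end{proof}

We also need to turn a binary representation of a regular matroid into a TU one. Put it in standard form $[I\ D]$, and consider the bipartite graph of $D$. A TU signing of $D$ exists, and in any TU signing the entries on each chordless cycle sum to $0$ modulo $4$ \cite{Sch}. These are linear equations over $\ff$ in the signs. It suffices to impose them on chordless cycles that span the cycle space, since any two solutions then differ by negating rows and columns.

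To find such cycles in $\NC$, order the vertices. For each vertex $v$ and each pair of earlier neighbors, take a shortest path between them through earlier non-neighbors of $v$, if there is one, and close it with $v$. The resulting cycles are chordless. Any cycle with last vertex $v$ is a sum of these cycles and of cycles on earlier vertices, so they span by induction.

\begin{proof}[Proof of Theorem~\ref{thm:list}]
We may assume that the matroid has a circuit. Let $g$ be the least weight of a circuit, and let $\tau$ be the least number for which $\{e\mid w_e\le\tau\}$ is dependent. Then $\tau\le g\le m\tau$. Delete the elements heavier than $\alpha m\tau$, and give the rest the polynomially bounded weights $\hat w_e=\lceil mw_e/\tau\rceil$. The least rounded weight $\hat g$ of a circuit can be computed as in Section~\ref{sec:search}, and $\hat g\ge mg/\tau\ge m$. So every $\alpha$-minimum circuit has rounded weight at most $\alpha mg/\tau+m\le(\alpha+1)\hat g$.

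Consider the vectors $x\in V\cap\{0,\pm1\}^E$ with $\sum_e\hat w_e|x_e|\le(\alpha+1)\hat g$. Each is a conformal sum of at most $\alpha+1$ signed circuits, all $(\alpha+1)$-minimum for $\hat w$. By Theorem~\ref{thm:count}, there are polynomially many such vectors. List them by Lemma~\ref{lem:enumerate}, retain the supports that are circuits, and compare their original weights.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apps}]
The distance $d$ is the size of a smallest circuit. A codeword of weight at most $\alpha d$ is supported on a disjoint union of at most $\alpha$ circuits, all $\alpha$-minimum. So the first part follows from Theorem~\ref{thm:list}.

Let $g$ be the size of a smallest circuit of $A$. The least $\ell_p$-norm of a nonzero lattice vector is $g^{1/p}$. A lattice vector within a factor $\alpha$ of this satisfies $\|x\|_1\le\|x\|_p^p\le\alpha^pg$. It is therefore a conformal sum of at most $\alpha^p$ signed circuits, all $\alpha^p$-minimum, and Theorem~\ref{thm:list} again applies.

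Finally, a closest vector to $t$ satisfies $\|x-t\|_\infty\le\|t\|_1$. Apply Theorem~\ref{thm:search} with the costs $|s-t_e|^p$ on this range.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recognize}]
A $\{0,\pm1\}$-matrix $D$ is TU exactly when the columns of $A=[I\ D]$ are unimodular. Compute the components and the two levels of decompositions used in Theorem~\ref{thm:value}. Reject if any step fails, or if some $T_X$ does not span $W_X$ or does not have the form in Lemma~\ref{lem:port}.

Test the torsos of small nodes, and the components with fewer than four elements, for unimodularity directly. For each remaining node at the second level, form the family $N$ of Lemma~\ref{lem:graphic}. Check that its parallel vectors agree up to sign. Then run Proposition~\ref{prop:realize} on its simplification and on the dual of that simplification, and check that one of the outputs is a realization. Accept if all checks succeed.

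If $D$ is TU, we accept by Lemma~\ref{lem:torso} and Claims~\ref{cl:conn} and~\ref{cl:either}. Conversely, if we accept, then every tested torso is unimodular. Across a tree edge with port $X$, the torsos on the two sides lie in $\spn X$ and $\spn{E\setminus X}$, and both sides contain $T_X$. Repeated use of Lemma~\ref{lem:glue}, first at the second level, then at the first, and then across components, shows that the columns of $A$ are unimodular.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:flow}}

This is the weighted matching theorem of \cite{CGGRT} together with a standard reduction, and we claim no novelty for it. For completeness we include a proof by Wronskians, following the ideas of \cite{GK,CGGRT,KS}.

Write the flow on each arc as its lower bound plus a sum of $0/1$ variables, whose costs are the successive differences of $f_e$. We obtain a unit-capacity flow problem with a prescribed net outflow $\beta_v$ at each vertex $v$. Assign a used arc to its tail and an unused arc to its head. The constraints say that $v$ receives exactly $\beta_v+\operatorname{indeg}(v)$ arcs. If one of these numbers is negative, the problem is infeasible. Otherwise, making that many copies of each $v$ gives a minimum-weight perfect matching problem with polynomially bounded weights. After shifting the weights and giving non-edges a large weight, we may assume that the graph is $K_{r,r}$ with integer weights $0\le w_{ij}\le w_{\max}$. Let $\mu$ be the optimum.

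Put $\delta=2r$ and $d=2r\delta w_{\max}+1$. Define a matrix $H(t)$ with columns $(i,a)$ and rows $(j,b)$, where $1\le i,j\le r$, $1\le a\le d$, and $0\le b<d+\delta$. Its entry is $t^{w_{ij}}$ times the coefficient of $(x+j)^b$ in the Taylor expansion of $(x-i)^{-a}$ at $x=-j$.

Take an optimal integer dual solution, so that $p_i+q_j\le w_{ij}$ and $\sum_ip_i+\sum_jq_j=\mu$. Since $q_j=\min_i(w_{ij}-p_i)$, we may shift it so that $0\le q_j\le w_{\max}$. Divide the columns of $H$ by $t^{p_i}$ and the rows by $t^{q_j}$, and set $t=0$. The resulting matrix $H_0$ retains only the blocks of the tight edges, and these edges contain a perfect matching.

We claim that $H_0$ has full column rank. A nonzero kernel vector $c$ gives rational functions $\phi_i=\sum_ac_{i,a}(x-i)^{-a}$. Let $S$ index the nonzero ones, and put $s=|S|$. They have distinct poles, so they are linearly independent and their Wronskian is nonzero. It vanishes at infinity, and its only poles are at the points of $S$, each of order at most $d+s-1$. So it has at most $s(d+s-1)$ finite zeros. On the other hand, if $j$ has a tight edge to $S$, the sum of the $\phi_i$ over its tight neighbors vanishes to order at least $d+\delta$ at $-j$. The Wronskian then vanishes there to order at least $d+\delta-s+1>d+s-1$. There are at least $s$ such $j$, a contradiction.

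A maximal minor of $H$ omits $r\delta$ rows. So its order at $t=0$ is at least
\[
d\sum_ip_i+(d+\delta)\sum_jq_j-\sum_{\text{omitted rows }(j,b)}q_j,
\]
and by the claim equality holds for some minor. Each displayed quantity is within $r\delta w_{\max}<d/2$ of $d\mu$. By the Cauchy--Binet formula, $\det(H^{\mathsf T}H)$ is the sum of the squares of these real polynomials, so its order is twice their least order. Compute this determinant, divide its order by $2d$, and round to obtain $\mu$. \qed

\section{Proof of Proposition~\ref{prop:realize}}

Parallel vectors in a unimodular family agree up to sign, so we may assume that the matroid $M$ is simple and $3$-connected. Leaving aside matroids with at most three elements, $M=M(G)$ for a $3$-connected graph $G$. We use Tutte's theory of bridges \cite{Tut}.

The \emph{bridges} of a cocircuit $C$ are the components of $M\setminus C$. They are the blocks of the two sides of the cut $C$. A bridge $J$ partitions $C$ into the parallel classes of $M/(E\setminus(C\cup J))$. Two bridges \emph{overlap} if $C$ is not the union of a class of the first and a class of the second. All of this can be computed by linear algebra.

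Two bridges on the same side of the cut do not overlap. Indeed, the class of $J$ at the vertex leading toward $J'$ and the class of $J'$ at the vertex leading toward $J$ cover $C$. Moreover, by a theorem of Bixby and Cunningham \cite{BC}, the overlap graph of the bridges of any cocircuit of a $3$-connected matroid is connected. So its unique bipartition sorts the edges outside $C$ into the two sides of the cut.

Choose a basis, which is a spanning tree of $G$, and do this for all its fundamental cocircuits in parallel. For each tree edge, we learn how it separates the other tree edges. Two tree edges are adjacent exactly when no third one separates them. Grouping the neighbors of a tree edge by side identifies its two ends. This determines the tree, and each remaining edge joins the ends of its fundamental path.

Orient $G$ arbitrarily. Its network matrix and the coordinate matrix of the given family are TU and have the same support. By Camion's theorem \cite[Chapter 20]{Sch}, they differ by negating rows and columns. Find these signs by solving a linear system over $\ff$, and reverse the corresponding arcs. \qed

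\end{document}
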